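\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\Piv}{Piv}

\title{Monotone Circuit Thresholds for Planted Dense Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Dense versus Random problem asks us to distinguish $G(n,n^{-\beta})$ from any graph that contains a random subgraph on $n^\gamma$ vertices of density $n^{-\alpha}$. Its conjectured hardness is the main reason to believe that the $n^{1/4}$ approximation ratio for densest $k$-subgraph is optimal. We determine the threshold of this problem for monotone Boolean circuits, in graphs and in $r$-uniform hypergraphs. Polynomial size suffices if $\alpha<\beta\gamma$, and size $\exp(n^{\Omega(1)})$ is necessary if $\alpha>\beta\gamma$. Consequently, monotone circuits need size $\exp(n^{\Omega(1)})$ to approximate densest $k$-subgraph within $n^{1/4-\epsilon}$.

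We also treat the planted version, in which both hypotheses have the same background density. We prove a size lower bound of $\exp(n^{\Omega(1)})$ in part of the conjectured hard region, and a depth lower bound of $n^{\Omega(1)}$ in a larger part. For $\alpha\ge\beta$ the depth bound holds all the way to the conjectured threshold $\alpha=\beta/2+2\gamma-1$. Its proof rests on a switching lemma for arbitrary monotone functions.
\end{abstract}

\tableofcontents

\section{Introduction}

The densest $k$-subgraph problem asks for $k$ vertices of a graph that span as many edges as possible. Bhaskara, Charikar, Chlamt\'a\v{c}, Feige and Vijayaraghavan \cite{BCCFV} approximate it within $n^{1/4+\epsilon}$. They derived their algorithm from an average-case problem whose conjectured hardness would make this ratio optimal \cite{BCCFV,CDK,CDM,CM}. Let $H$ be a random graph of density $p=n^{-\alpha}$ on a random set of about $n^\gamma$ vertices, and let $q=n^{-\beta}$. The problem has two standard versions:
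\begin{itemize}
\item in the \emph{semirandom} version, called Dense versus Random, we must distinguish $G(n,q)$ from an arbitrary graph containing $H$;
\item in the \emph{planted} version, we must distinguish $G(n,q)$ from $G(n,q)\cup H$.
\end{itemize}
For $\gamma\le1/2$, both are conjectured to be hard beyond the \emph{log-density threshold} $\alpha=\beta\gamma$. For $\gamma>1/2$, the planted version is conjectured to be hard when $\alpha>\beta/2+2\gamma-1$, which is where counting edges stops working.

Unconditional evidence for such conjectures has to come from restricted models of computation. We study \emph{monotone circuits}, which are built from AND and OR gates. This is a natural class for the problem. Having a dense subgraph is a monotone property, and the tests that attain the conjectured thresholds in the planted version, edge counts and small subgraph counts, have small monotone circuits.

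We settle the semirandom version for this class. For every $\gamma\in(0,1)$ and every uniformity, the monotone complexity jumps from polynomial to $\exp(n^{\Omega(1)})$ at $\alpha=\beta\gamma$. For the planted version, suppose that counting edges fails. We show that size $\exp(n^{\Omega(1)})$ is needed when $\alpha/\gamma>(2+3\beta)/4$, and that depth $n^{\Omega(1)}$ is needed when $\alpha/\gamma>4\beta/(2+\beta)$. The depth bound is sharp throughout $\alpha\ge\beta$. For the planted version with $\alpha<\beta$, our bounds do not reach the log-density threshold, and the remaining region stays open.

\subsection{Relation to prior work}

\paragraph{Evidence for the log-density threshold.}
Sherali--Adams lower bounds at the threshold were proved in \cite{BCGVZ} for one choice of parameters and in \cite{CM} in general. Jones, Potechin, Rajendran and Xu \cite{JPRX} proved sum-of-squares lower bounds for $\gamma<1/2$. Dhawan, Mao and Wein \cite{DMW} found the threshold for low-degree polynomial tests in graphs and hypergraphs. When the densities inside and outside the planted set are within a constant factor, Hajek, Wu and Xu \cite{HWX} derived hardness from the planted clique conjecture. We know of no earlier monotone lower bound at the log-density threshold.

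We use two ideas from \cite{DMW}. The first is to condition on the planted part having no small subgraph of unusually high density. The second is to test for a balanced hypergraph of prescribed density.

\paragraph{Monotone circuits on random inputs.}
Our size bounds use the approximation method of Razborov \cite{Raz} and Alon and Boppana \cite{AB}, in the form based on robust sunflowers \cite{Ros14,CKR,CFMSY}. Proposition~\ref{prop:spread} is a version of this known argument, and we prove it for completeness. Rossman \cite{Ros14} used the method for $k$-clique on random graphs at two densities. His proof fixes a background graph and applies a one-sided bound to the restricted circuit, and we do the same; see also \cite{She}. B\l{}asiok and Meierh\"ofer \cite{BM} proved that monotone circuits cannot separate a large isolated clique from $G(n,1/2)$. What we add is a comparison between two planted models, which depends only on their log-densities (Proposition~\ref{prop:compare}).

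\paragraph{Equal background densities.}
The approximation method needs negative examples with extra edges, and in the planted version these edges must be statistically invisible. This makes average-case monotone lower bounds delicate; see \cite{Ros15}, which proves such bounds for formulas. We obtain our size bound by placing the extra edges on a hidden set of $n^{2/3}$ vertices. Our depth bound does not use sunflowers. It adds the extra edges in many rounds and counts pivotal edges.

\subsection*{Notation}
All parameters other than $n$ are fixed, $n\to\infty$, and ``w.h.p.''\ means with probability $1-o(1)$. We identify a hypergraph $T$ on $[n]$ with its edge set. Thus $|T|$ is its number of edges, and $V(T)$ is the set of vertices covered by them. A monotone circuit has fan-in-two AND and OR gates, one input for each potential edge, and the constants $0$ and $1$. Its size is its number of gates. A \emph{minterm} of a monotone function is a minimal set that it accepts. For a finite set $X$, we let $X_q$ contain each element of $X$ independently with probability $q$.

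\section{Main results}\label{sec:main}

Fix $r\ge2$, $0<\beta<r-1$, $\alpha>0$ and $0<\gamma<1$, and put
\[
p=n^{-\alpha},\qquad q=n^{-\beta},\qquad k=n^{\gamma},\qquad \rho=k/n .
\]
We work with two independent random $r$-uniform hypergraphs on $[n]$.
\begin{itemize}
\item $G_q$ contains each $r$-set independently with probability $q$.
\item $H=H_{\gamma,\alpha}$ is obtained by drawing $K=[n]_\rho$ and then including each $r$-subset of $K$ independently with probability $p$.
\end{itemize}
The second definition also makes sense for $\gamma=1$, and $H_{1,\beta}$ has the law of $G_q$.

\begin{definition}
The advantage of a circuit $C$ on random inputs $Y$ and $Y'$ is
\[
\Adv(C;Y,Y')=\P(C(Y)=1)-\P(C(Y')=1).
\]
\end{definition}

A monotone circuit accepts every hypergraph containing $H$ exactly when it accepts $H$. It therefore solves the semirandom problem exactly when $\Adv(C;H,G_q)=1-o(1)$. All the $o(1)$ terms in our lower bounds are uniform over circuits.

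\begin{theorem}[Semirandom version]\label{thm:semi}
Let $r,\alpha,\beta,\gamma$ be as above.
\begin{itemize}
\item (Lower bound) If $\alpha>\beta\gamma$, there is $c>0$ such that every monotone circuit $C$ of size at most $\exp(n^c)$ satisfies
\[
\Adv(C;H,G_q)\le o(1)\qquad\text{and}\qquad \Adv\big(C;G_q\cup H,\,G_{(1+n^{-c})q}\big)\le o(1).
\]
\item (Upper bound) If $\alpha<\beta\gamma$, some monotone circuit of polynomial size has $\Adv(C;H,G_q)=1-o(1)$. For $r=2$, there is such a circuit that accepts every graph having a subgraph on between $k/2$ and $2k$ vertices with average degree at least $kp/4$.
\end{itemize}
\end{theorem}

The second inequality shows that the lower bound survives when the two background densities differ only by a factor $1+n^{-c}$. The theorem has no change of behavior at $\gamma=1/2$. In contrast, an eigenvalue bound solves the semirandom graph problem in polynomial time beyond the log-density threshold when $\gamma>1/2$ \cite{BCCFV}. In that range, negations give a superpolynomial saving.

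\begin{corollary}\label{cor:approx}
Fix $r\ge2$, $\gamma\in(0,1)$ and $\epsilon>0$, and let $k'=\lceil2n^\gamma\rceil$. There are $c>0$ and $m=m(n)$ such that, for large $n$, no monotone circuit of size $\exp(n^c)$ does both of the following:
\begin{itemize}
\item accept every $r$-uniform hypergraph in which some $k'$ vertices span at least $m$ edges;
\item reject every one in which all sets of $k'$ vertices span at most $m/n^{(r-1)\gamma(1-\gamma)-\epsilon}$ edges.
\end{itemize}
\end{corollary}

At $\gamma=1/2$ the ratio is $n^{(r-1)/4-\epsilon}$. For graphs, this is the exponent of the algorithm in \cite{BCCFV}.

\begin{theorem}[Planted version]\label{thm:planted}
Let $r=2$.
\begin{itemize}
\item (Size lower bound) If $\alpha>\beta/2+2\gamma-1$ and $\alpha/\gamma>(2+3\beta)/4$, there is $c>0$ such that every monotone circuit of size at most $\exp(n^c)$ has $\Adv(C;G_q\cup H,G_q)=o(1)$.
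\item (Depth lower bound) If $\alpha>\beta/2+2\gamma-1$ and $\alpha/\gamma>4\beta/(2+\beta)$, there is $c>0$ such that every monotone circuit of depth at most $n^c$ has $\Adv(C;G_q\cup H,G_q)=o(1)$.
\item (Upper bound) If $\alpha<\beta/2+2\gamma-1$, some monotone circuit of depth $O(\log n)$ has $\Adv(C;G_q\cup H,G_q)=1-o(1)$.
\end{itemize}
\end{theorem}

Suppose $\alpha\ge\beta$ and $\alpha>\beta/2+2\gamma-1$. Then
\[
\frac{\alpha}{\gamma}>\frac{2\alpha}{1+\alpha-\beta/2}\ge\frac{4\beta}{2+\beta},
\]
so the last two parts locate the depth threshold exactly for $\alpha\ge\beta$. At $\alpha=\beta$ it is the threshold $\gamma=1/2+\beta/4$ of \cite{HWX}. Since monotone formulas can be balanced \cite{Weg}, the depth bound also gives formula size $\exp(n^{\Omega(1)})$.

These bounds are computational rather than statistical. Scanning all sets of about $k$ vertices detects $H$ whenever $\alpha<\min\{\gamma,(\beta+\gamma)/2\}$ (see \cite{AV}). For all $\beta,\gamma\in(0,2/3)$, both this condition and the hypotheses of the size bound hold on a nonempty interval of $\alpha$.

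Section~\ref{sec:size} proves the size bounds, Section~\ref{sec:depth} the depth bound, and Section~\ref{sec:upper} the upper bounds.

\section{Lower bounds on size}\label{sec:size}

The size bounds follow from a single comparison. A small monotone circuit that accepts a planted subgraph must also accept a larger planted subgraph with a smaller value of $\alpha/\gamma$.

\begin{proposition}\label{prop:compare}
Let $0<\gamma<\gamma'\le1$ and $0<\alpha'/\gamma'<\alpha/\gamma$. There is $c>0$ such that, for every monotone circuit $C$ of size at most $\exp(n^c)$ and every random hypergraph $G$ independent of $H_{\gamma,\alpha}$ and $H_{\gamma',\alpha'}$,
\[
\Adv\big(C;\,G\cup H_{\gamma,\alpha},\,G\cup H_{\gamma',\alpha'}\big)\le o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:semi} (lower bound)]
For the first inequality, take $G=\varnothing$, $\gamma'=1$ and $\alpha'=\beta$. For the second, take $G=G_q$, $\gamma'=1$ and $\beta<\alpha'<\alpha/\gamma$. Then $G_q\cup H_{1,\alpha'}$ has independent edges, each present with probability at most $q+n^{-\alpha'}$. This is at most $(1+n^{-c})q$ once $c\le\alpha'-\beta$, and monotonicity finishes the proof.
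\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
We may assume $\epsilon<(r-1)\gamma(1-\gamma)$. Take $\beta=(r-1)\gamma$ and $\alpha=\beta\gamma+\epsilon/2$. W.h.p.\ $|K|\le k'$ and $H$ has at least
\[
m=\Omega(k^rp)=\Omega\big(k\,n^{(r-1)\gamma(1-\gamma)-\epsilon/2}\big)
\]
edges. A fixed set of $k'$ vertices spans $O(k)$ edges of $G_q$ in expectation. By Chernoff's bound, it spans more than $2k'\log_2n$ edges with probability at most $n^{-2k'}$, so w.h.p.\ no such set does. A circuit as in the statement would thus have advantage $1-o(1)$, contrary to Theorem~\ref{thm:semi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planted} (size lower bound)]
If $\gamma\ge2/3$, Lemma~\ref{lem:invisible} below shows that no test has nonvanishing advantage. Otherwise let $\gamma'=2/3$. The hypothesis on $\alpha/\gamma$ lets us choose $\alpha'$ with
\[
\beta/2+2\gamma'-1=\beta/2+1/3<\alpha'<\alpha\gamma'/\gamma .
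\]
By Proposition~\ref{prop:compare}, $C$ accepts $G_q\cup H_{\gamma',\alpha'}$ at least as often as $G_q\cup H$, up to $o(1)$. By Lemma~\ref{lem:invisible}, the former is within $o(1)$ of $G_q$ in total variation. This bounds the advantage by $o(1)$, and it is nonnegative by monotonicity.
\end{proof}

\subsection{Spread distributions}

We use the robust sunflower lemma of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}, with the bound of \cite{Rao,BCW}.

\begin{lemma}\label{lem:sunflower}
There is an absolute constant $C_0\ge1$ with the following property. Let $q,\varepsilon\in(0,1/2]$ and $m\ge1$, and let $\calF$ be a family of more than $(C_0q^{-1}\log(m/\varepsilon))^m$ subsets of $X$ of size $m$. Then some member of $\calF$ has a proper subset $Y$ such that $Y\cup X_q$ contains a member of $\calF$ with probability at least $1-\varepsilon$.
\end{lemma}

\begin{proposition}\label{prop:spread}
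Let $|X|=M$, $w\ge1$ and $q\in(0,1/2]$, and put
\[
\varepsilon=2^{-w}(M+1)^{-2w},\qquad R=C_0q^{-1}\log(2w/\varepsilon).
\]
Let $A$ be a random subset of $X$ with $\P(T\subseteq A)\le\kappa^{|T|}$ whenever $|T|\le2w$. If $R\kappa\le1/2$, then every monotone circuit $C$ of size $s$ on $X$ satisfies
\[
\Adv(C;A,X_q)\le 2R\kappa+s2^{-w}.
\]
\end{proposition}

\begin{proof}
We assign to each gate a monotone \emph{approximator}. Its minterms will have size at most $w$, and there will be at most $R^m$ of each size $m\ge1$. Inputs and constants approximate themselves.

At a gate, let $h$ be the AND or the OR of the two incoming approximators, so that its minterms have size at most $2w$. Starting from $h^*=h$, repeat the following step as long as possible: find $Y$ with
\[
|Y|\le2w,\qquad h^*(Y)=0,\qquad \P(h^*(Y\cup X_q)=1)\ge1-\varepsilon,
\]
and let $h^*$ also accept all supersets of $Y$. One step changes $h^*(X_q)$ with probability at most $\P(h^*(X_q)=0\mid Y\subseteq X_q)\le\varepsilon$, and there are at most $(M+1)^{2w}$ steps. Hence $\P(h^*(X_q)>h(X_q))\le2^{-w}$.

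The final $h^*$ has at most $R^m$ minterms of each size $m\le2w$. Otherwise Lemma~\ref{lem:sunflower} would give a proper subset of a minterm that allows one more step. Let the approximator $f$ keep the minterms of $h^*$ of size at most $w$. Then
\[
\P(f(X_q)>h(X_q))\le2^{-w},\qquad \P(f(A)<h(A))\le\sum_{m=w+1}^{2w}(R\kappa)^m\le2^{-w}.
\]

Now let $f$ approximate the output. By monotonicity and a union bound over the gates, each of the events $f(X_q)>C(X_q)$ and $f(A)<C(A)$ has probability at most $s2^{-w}$. If $f\equiv1$, then $\P(C(X_q)=1)\ge1-s2^{-w}$. Otherwise $\P(f(A)=1)\le\sum_{m\ge1}(R\kappa)^m\le2R\kappa$, so $\P(C(A)=1)\le2R\kappa+s2^{-w}$. The bound holds in both cases.
\end{proof}

\subsection{Removing rare dense subgraphs}

The hypergraph $H$ is not spread enough as it stands. For a large clique $T$, the probability $\P(T\subseteq H)$ is close to $p^{|T|}$ on the exponential scale. As in \cite{DMW}, we discard the unlikely outcomes in which such subgraphs occur.

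\begin{lemma}\label{lem:sparse}
Let $0<\theta<\alpha/\gamma$. There is $c_0>0$ such that the following event $\calE$ holds w.h.p.: every $T\subseteq H$ with $|T|\le n^{c_0}$ satisfies $|V(T)|\ge\theta|T|$.
\end{lemma}

\begin{proof}
If $\calE$ fails, then for some $\ell\le rn^{c_0}$ there are $\ell$ vertices of $K$ spanning at least $m_\ell=\lfloor\ell/\theta\rfloor+1$ edges of $H$. For small $c_0$ we have $\ell^rp\le1$, so this has probability at most
\[
\sum_{1\le\ell\le rn^{c_0}}(n\rho)^\ell(\ell^rp)^{m_\ell}\le\sum_{\ell\ge1}\Big(n^\gamma\big(r^rn^{rc_0-\alpha}\big)^{1/\theta}\Big)^\ell .
\]
The sum is $o(1)$ once $rc_0<\alpha-\theta\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Choose $\theta$ with $\alpha'/\gamma'<\theta<\alpha/\gamma$, and take $c_0$ and $\calE$ from Lemma~\ref{lem:sparse}. Let $S$ be the hidden vertex set of $H_{\gamma',\alpha'}$. Generate the hidden set $K$ of $H=H_{\gamma,\alpha}$ by keeping each vertex of $S$ with probability $n^{\gamma-\gamma'}$. Let $A=H$ on $\calE$ and $A=\varnothing$ otherwise, so that $A=H$ w.h.p.

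Condition on $S$ and $G$, and let $X=\binom{S}{r}$. Then $H_{\gamma',\alpha'}$ has the law of $X_{q'}$ with $q'=n^{-\alpha'}$. Consider $T\subseteq X$ with $|T|\le n^{c_0}$. If $|V(T)|<\theta|T|$, then $T\not\subseteq A$. Otherwise, since $\alpha>\theta\gamma$,
\[
\P(T\subseteq A\mid S)\le n^{-(\gamma'-\gamma)|V(T)|-\alpha|T|}\le n^{-((\gamma'-\gamma)\theta+\alpha)|T|}\le n^{-\gamma'\theta|T|}.
\]

The map $Y\mapsto C(G\cup Y)$ on subsets of $X$ is computed by a monotone circuit no larger than $C$. Apply Proposition~\ref{prop:spread} to it, with density $q'$, with $\kappa=n^{-\gamma'\theta}$, and with $w=\lfloor n^{2c}\rfloor$, where $2c<\min\{c_0,\gamma'\theta-\alpha'\}$. Then
\[
R\kappa=O\big(w\,n^{\alpha'-\gamma'\theta}\log n\big)=o(1),\qquad \exp(n^c)\,2^{-w}=o(1),
\]
uniformly in $S$ and $G$. Averaging over $S$ and $G$ completes the proof.
\end{proof}

\subsection{An invisible planted subgraph}

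From here to the end of Section~\ref{sec:depth}, $r=2$. We use a standard second moment identity. Suppose that, given a random set $K$, a graph has independent edges with probabilities $q+\Delta_e(K)$. If $K'$ is an independent copy of $K$, the $\chi^2$-divergence of this graph from $G_q$ satisfies
\begin{equation}\label{eq:chi}
1+\chi^2=\E\prod_e\Big(1+\frac{\Delta_e(K)\Delta_e(K')}{q(1-q)}\Big).
\end{equation}
The next lemma is a special case of known statistical lower bounds \cite{AV,HWX}. We include the short proof for our model.

\begin{lemma}\label{lem:invisible}
If $2/3\le\gamma<1$ and $\alpha>\beta/2+2\gamma-1$, then the total variation distance between $G_q\cup H$ and $G_q$ is $o(1)$.
\end{lemma}

\begin{proof}
We may condition on $|K|\le2k$, which holds w.h.p. Here $\Delta_e(K)=p(1-q)$ for $e\subseteq K$, and $\Delta_e(K)=0$ otherwise. Put $\lambda=p^2/q$, and let $Z$ be binomial with parameters $n$ and $\rho^2$. Its mean is $\mu=k^2/n\to\infty$. By \eqref{eq:chi},
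\[
1+\chi^2\le(1+o(1))\,\E\big[e^{\lambda Z^2/2}\mathbf 1\{Z\le2k\}\big].
\]
The hypotheses give $\lambda k\le\lambda\mu^2=o(1)$. The values $Z\le8\mu$ therefore contribute at most $e^{32\lambda\mu^2}=1+o(1)$. For $8\mu<j\le2k$, we have $\P(Z=j)\le(e\mu/j)^j\le(e/8)^j$ and $e^{\lambda j^2/2}\le e^{\lambda kj}$. These values contribute $o(1)$, so $\chi^2=o(1)$.
\end{proof}

\section{Lower bound on depth}\label{sec:depth}

The main work of this section is the following case.

\begin{proposition}\label{prop:depth}
Let $1/2<\gamma<1$, $\alpha\ge\beta$ and $\alpha>\beta/2+2\gamma-1$. There is $c>0$ such that every monotone circuit of depth at most $n^c$ has $\Adv(C;G_q\cup H,G_q)=o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:planted} (depth lower bound)]
Let $\gamma'=1/2+\beta/4$. If $\gamma\ge\gamma'$, then $\alpha>\beta/2+2\gamma-1\ge\beta$, and Proposition~\ref{prop:depth} applies directly. Otherwise, since $\alpha/\gamma>\beta/\gamma'$, we can choose $\alpha'$ with
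\[
\beta/2+2\gamma'-1=\beta<\alpha'<\alpha\gamma'/\gamma .
\]
A circuit of depth $d$ has at most $2^d$ gates feeding its output. For small $c$, Proposition~\ref{prop:compare} therefore lets us replace $H$ by $H_{\gamma',\alpha'}$. Now apply Proposition~\ref{prop:depth} with parameters $(\gamma',\alpha')$.
\end{proof}

To prove Proposition~\ref{prop:depth}, we add a statistically invisible set of edges to $G_q$ in many rounds. We show that a gate which accepts $G_q\cup H$ needs only a few edges of $H$ once enough rounds have passed. An AND gate may double the number of edges needed, and further rounds bring it back down.

\subsection{Adding edges in rounds}

Define $\xi>0$ by $k^2p/(n\sqrt q)=n^{-3\xi}$. Fix $0<\theta<\alpha/\gamma$, and take $c_0$ and $\calE$ from Lemma~\ref{lem:sparse}. Put $\zeta=\xi\theta/8$ and fix
\[
0<c<\min\{c_0,\ \xi/2,\ \zeta/6\}.
\]
Set
\[
w=\lfloor n^c\rfloor,\qquad J=w(w+1),\qquad \tau=n^{-\xi}\sqrt q/k,\qquad \sigma=\tau/J .
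\]
We have $J\le n^\xi$ for large $n$. Since $k\ge\sqrt n$ and $nq\to\infty$, it follows that
\begin{equation}\label{eq:params}
\tau\le n^{-\xi}\sqrt{q/n}=o(q),\qquad \rho p/\sigma=Jn^{-2\xi}\le n^{-\xi}.
\end{equation}

Let $Y_0=G_q$. Given $K$, obtain $Y_t$ from $Y_{t-1}$, for $t=1,\dots,J$, by adding each pair $e$ independently with probability $1-\exp(-\sigma(\rho+|e\cap K|))$. Given $K$, this process is independent of $H$. The pairs are independent, with
\begin{equation}\label{eq:absent}
a_e(t):=\P(e\notin Y_t\mid K)=(1-q)\exp\big(-t\sigma(\rho+|e\cap K|)\big)\in[1-2q,\,1-q].
\end{equation}

Let $\calD$ be the event that $Y_J$ has maximum degree at most $nq+\sqrt{nq}\log n$. Given $K$, every expected degree is at most $nq+3\tau n=nq+o(\sqrt{nq})$. Chernoff's bound shows that $\calD$ holds w.h.p.

\begin{lemma}\label{lem:rounds}
The total variation distance between $Y_J$ and $G_q$ is $o(1)$.
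\end{lemma}

\begin{proof}
Condition on $|K|\le2k$. We have $0\le\Delta_e(K)\le(1-q)\tau(\rho+|e\cap K|)$. For $|K|,|K'|\le2k$,
\begin{align*}
\sum_e(\rho+|e\cap K|)(\rho+|e\cap K'|)
&\le k^2/2+k(|K|+|K'|)+|K||K'|+n|K\cap K'|\\
&\le9k^2+n|K\cap K'|.
\end{align*}
Let $Z$ be binomial with parameters $n$ and $\rho^2$, and let $u=n^{-2\xi}n/k^2\le1$. Since $\tau^2/q=n^{-2\xi}/k^2$, \eqref{eq:chi} gives
\[
1+\chi^2\le(1+o(1))\,e^{9n^{-2\xi}}\,\E e^{uZ}\le(1+o(1))\exp\big(9n^{-2\xi}+2uk^2/n\big)=1+o(1).\qedhere
\]
\end{proof}

\subsection{A switching lemma}

For a monotone function $g$ on graphs, define
\[
m_g(t)=\min\{|T|:T\subseteq H,\ g(Y_t\cup T)=1\},
\]
with $\min\varnothing=\infty$. This quantity is nonincreasing in $t$. We say that $g$ \emph{stalls at $(t,m)$} if $m_g(t-1)=m_g(t)=m$. The following lemma makes no assumption on the complexity of $g$.

\begin{lemma}\label{lem:switch}
For large $n$, every monotone $g$, every $1\le t\le J$ and every $1\le m\le2w$,
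\[
\P\big(\{g\text{ stalls at }(t,m)\}\cap\calE\cap\calD\big)\le n^{-\zeta m}.
\]
\end{lemma}

For a graph $z$, let $\Piv(z)$ be the set of edges $e\in z$ with $g(z)=1$ and $g(z\setminus\{e\})=0$. A stall will produce a graph in which $m$ edges of $H$ are pivotal and no newly added edge is pivotal. The first property is unlikely when there are few pivotal edges, and the second is unlikely when there are many. The next lemma balances the two.

\begin{lemma}\label{lem:count}
Let $b=\sigma/(4q)$ and $1\le m\le2w$. For large $n$ and every graph $P$ on $[n]$,
\[
\sum_{\substack{T\subseteq P,\ |T|=m\\ |V(T)|\ge\theta m}}(2\rho)^{|V(T)|}\Big(\frac{ep}{q}\Big)^m\exp\Big(-b\rho|P|-b\sum_{v\in V(T)}\deg_P(v)\Big)\le n^{-\zeta m}.
\]
\end{lemma}

\begin{proof}
Suppose $T$ has $\ell\le2m$ vertices and $j$ components. List its vertices $v_1,\dots,v_\ell$ as follows. First list one edge from each component, smaller endpoint first. Then list the other $\ell-2j$ vertices so that each has a \emph{parent}, which is an earlier vertex adjacent to it in $T$.

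The \emph{scheme} of $T$ records $j$, $\ell$, the positions of the parents, and the $m$ pairs of positions that form edges. There are at most $(2m)^{2+2m+2m}\le(2m)^{6m}$ schemes. The scheme and the list together determine $T$.

Fix a scheme, and let $c_i$ be the number of children of position $i$, so that $\sum_ic_i=\ell-2j$. For $x>0$ and integers $0\le h\le2m$, we have $e^{-x}\le h!/x^h\le(2m/x)^h$. The exponential factor is therefore at most
\[
\Big(\frac{2m}{b\rho}\Big)^j\Big(\frac{2m}{b}\Big)^{\ell-2j}\cdot|P|^{-j}\prod_{i=1}^\ell\deg_P(v_i)^{-c_i}.
\]
The expression after the dot is the probability of obtaining the list by drawing $j$ uniform edges of $P$ and then a uniform $P$-neighbor of the parent for each later position. Its sum over all lists is at most $1$.

Since $p\le q$ and $m\ge\ell-j$, the scheme contributes at most
\[
2^\ell e^m\Big(\frac pq\Big)^m\Big(\frac{2m\rho}{b}\Big)^{\ell-j}\le(4e)^m\Big(\frac{8m\rho p}{\sigma}\Big)^{\ell-j}.
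\]
By \eqref{eq:params} and $c<\xi/2$, we have $8m\rho p/\sigma\le n^{-\xi/2}$. Also $\ell-j\ge\ell/2\ge\theta m/2$. The contribution is thus at most $(4e)^mn^{-2\zeta m}$. Summing over schemes proves the lemma, because $4e(2m)^6\le n^\zeta$ for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Suppose that $g$ stalls at $(t,m)$ and that $\calE$ and $\calD$ hold. Choose $T\subseteq H$ with $|T|=m$ and $g(Y_{t-1}\cup T)=1$, and put $z=Y_t\cup T$. Then:
\begin{enumerate}
\item[(a)] $T\cap Y_t=\varnothing$ and $T\subseteq\Piv(z)$, because no proper subset of $T$ suffices at time $t$;
\item[(b)] no edge of $Y_t\setminus Y_{t-1}$ lies in $\Piv(z)$, because $Y_{t-1}\cup T$ is already accepted;
\item[(c)] $|V(T)|\ge\theta m$, and $z\setminus T$ has maximum degree at most $nq+\sqrt{nq}\log n$.
\end{enumerate}
We take a union bound over deterministic pairs $(z,T)$ with $|T|=m$ and $T\subseteq\Piv(z)$ that satisfy (c). Fix such a pair, and write $V=V(T)$, $\ell=|V|$ and $P=\Piv(z)$.

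The event $T\subseteq H$ has probability $\rho^\ell p^m$. Given this event, $K$ has the law of $K_0\cup V$, where $K_0=[n]_\rho$. Let $\nu_L$ be the law of $Y_t$ given $K=L$.

We first bound $\nu_{K_0\cup V}(z\setminus T)$. Consider adding one new vertex $v$ to a set $L$. By \eqref{eq:absent}, for each pair containing $v$, the probability of being absent is multiplied by $e^{-t\sigma}$. The probability of being present is multiplied by at most $1+t\sigma(1-q)/q$. If $v$ has degree $d$ in $z\setminus T$, then $\nu_L(z\setminus T)$ is multiplied by at most
\[
\exp\Big(t\sigma\Big(\frac{d(1-q)}q-(n-1-d)\Big)\Big)\le\exp\big(\tau(1+\sqrt{n/q}\,\log n)\big)\le2,
\]
where we used (c) and \eqref{eq:params}. Each pair is present with probability at least $q$, so
\begin{equation}\label{eq:change}
\nu_{K_0\cup V}(z\setminus T)\le2^\ell\,\nu_{K_0}(z\setminus T)\le2^\ell q^{-m}\,\nu_{K_0}(z).
\end{equation}

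Next we bound the probability of (b). Given $K\supseteq V$ and $Y_t=z\setminus T$, the edges $e$ of $Y_t$ are absent from $Y_{t-1}$ independently, with probabilities
\[
\frac{a_e(t-1)-a_e(t)}{1-a_e(t)}\ge\frac{\tfrac12\,\sigma(\rho+|e\cap K|)}{2q}\ge b(\rho+|e\cap V|).
\]
Since $3b\le1$, the conditional probability of (b) is at most
\begin{equation}\label{eq:avoid}
\exp\Big(-b\sum_{e\in P\setminus T}(\rho+|e\cap V|)\Big)\le e^m\exp\Big(-b\rho|P|-b\sum_{v\in V}\deg_P(v)\Big).
\end{equation}

Multiply $\rho^\ell p^m$ by \eqref{eq:change} and \eqref{eq:avoid}, and average over $K_0$. The pair $(z,T)$ contributes at most $\E\,\nu_{K_0}(z)$ times the summand of Lemma~\ref{lem:count}, with $P=\Piv(z)$. For fixed $z$, the sum over $T$ is thus at most $n^{-\zeta m}\,\E\,\nu_{K_0}(z)$. Finally, $\sum_z\E\,\nu_{K_0}(z)=1$.
\end{proof}

\subsection{Induction over the circuit}

\begin{proof}[Proof of Proposition~\ref{prop:depth}]
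Let $C$ have depth at most $w$. We may assume that it has at most $2^w$ gates, and we identify each gate with the function it computes. By Lemma~\ref{lem:switch}, the following hold simultaneously, except with probability at most
\[
\P(\calE^c)+\P(\calD^c)+2^wJ\sum_{m>w}n^{-\zeta m}+w\sum_{m\ge1}n^{-\zeta m}=o(1).
\]
\begin{enumerate}
\item[(i)] No gate stalls at any $(t,m)$ with $w<m\le2w$.
\item[(ii)] The output does not stall at any $(t,m)$ with $w^2<t\le J$ and $1\le m\le w$.
\end{enumerate}

Assume (i) and (ii). We claim that every input or gate $g$ of depth $i$ with $g(G_q\cup H)=1$ satisfies $m_g(iw)\le w$. For an input or a constant, $m_g(0)\le1$.

Now let $g$ have depth $i\ge1$. If $g$ is an OR gate, one of its inputs accepts $G_q\cup H$, and induction gives $m_g((i-1)w)\le w$. If $g$ is an AND gate, both inputs accept, and the union of their two sets gives $m_g((i-1)w)\le2w$. Suppose that $m_g(iw)>w$. The $w+1$ nonincreasing values $m_g((i-1)w),\dots,m_g(iw)$ then lie in $\{w+1,\dots,2w\}$. Two consecutive ones are equal, contrary to (i). This proves the claim.

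If $C(G_q\cup H)=1$, the claim gives $m_C(w^2)\le w$. The same pigeonhole argument, applied to the last $w$ rounds and using (ii), gives $m_C(J)=0$. In other words, $C(Y_J)=1$. Therefore
\[
\P(C(G_q\cup H)=1)\le\P(C(Y_J)=1)+o(1)=\P(C(G_q)=1)+o(1),
\]
where the last step is Lemma~\ref{lem:rounds}.
\end{proof}

\section{Upper bounds}\label{sec:upper}

Both upper bounds use known tests, which we only need to recognize as small monotone circuits.

\begin{proof}[Proof of Theorem~\ref{thm:semi} (upper bound)]
A hypergraph is \emph{balanced} if no subhypergraph has a larger ratio of edges to vertices. Balanced $r$-uniform hypergraphs exist for every rational ratio above $1/(r-1)$ \cite{RV,MP}. Following \cite{DMW}, fix a balanced $F$ with $\ell$ vertices and $m$ edges such that
\[
1/\beta<m/\ell<\gamma/\alpha .
\]
Let $C$ test whether its input contains a copy of $F$. This is an OR of $O(n^\ell)$ ANDs.

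The expected number of copies in $G_q$ is $O(n^{\ell-\beta m})=o(1)$. Given $K$ with $|K|\ge k/2$, the variance of the number of copies in $H$, divided by its squared mean, is
\[
O\Big(\sum_{\varnothing\ne F'\subseteq F}k^{-|V(F')|}p^{-|F'|}\Big).
\]
This is $o(1)$, because $|F'|/|V(F')|\le m/\ell<\gamma/\alpha$. Thus $H$ contains $F$ w.h.p.

For $r=2$ we use a theorem of Janzer, Sudakov and Tomon \cite{JST}. For $s>2$ and $\epsilon>0$ there is $t$ such that, for large $N$, every $N$-vertex graph of average degree at least $N^{1-2/s+\epsilon}$ has a subgraph of average degree at least $s$ on at most $t$ vertices. Choose $2/\beta<s<2\gamma/\alpha$. Since $kp=k^{1-\alpha/\gamma}$, the theorem applies, for small $\epsilon$, to every subgraph described in the statement. Let $C$ test for a subgraph of average degree at least $s$ on at most $t$ vertices. It has polynomial size, and it rejects $G_q$ w.h.p.\ because $\beta s/2>1$. Finally, $H$ itself is w.h.p.\ a subgraph of the kind described, so $C$ accepts it.
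\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planted} (upper bound)]
The hypothesis says that $k^2p/(n\sqrt q)\to\infty$. The number of edges of $G_q$ has standard deviation $O(n\sqrt q)$, while w.h.p.\ $H$ has at least $k^2p/4$ edges outside $G_q$. Accepting when there are at least $\binom n2q+k^2p/8$ edges therefore has advantage $1-o(1)$. Threshold functions have monotone circuits of logarithmic depth \cite{Val}.
\end{proof}

\end{document}
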